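\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Qb}{\overline Q}
\newcommand{\Ht}{\widetilde H}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Out}{Out}

\title{A dimension bound for hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that the limit set of a discrete group generated by finitely many reflections of a real hyperbolic space has topological dimension at most $290$, whatever the dimension of the space. In particular, hyperbolic Coxeter polyhedra of finite volume exist only up to dimension $291$; the bound of Prokhorov and Khovanskii was $995$. The proof rests on comparing \emph{horospherical combinations} of mirrors.
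\end{abstract}

\section*{Introduction}
\subsection{Context}

Hyperbolic reflection groups of finite covolume live only in small dimensions. Vinberg \cite{Vin84} proved that a compact Coxeter polyhedron in $\Hy^N$ requires $N\le 29$. For polyhedra of finite volume, Prokhorov \cite{Pro} and Khovanskii \cite{Kho} obtained $N\le 995$ in 1986, and to my knowledge this bound has not been lowered since. The highest-dimensional known example, due to Borcherds \cite{Bor}, has $N=21$. These bounds come from Nikulin's method \cite{Nik} of averaging over the faces of a polytope, which needs the boundary of the polyhedron to be a sphere.

\smallskip

If nothing is assumed about the volume, reflection groups exist for every $N$. Their size is then measured by the topological dimension of the limit set, or by the virtual cohomological dimension. One is led to the following question.

\begin{center}
\emph{Can the limit set of a finitely generated hyperbolic reflection group\\ have arbitrarily large dimension?}
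\end{center}

The abstract version of the question goes back to Moussong, and it has a positive answer: Januszkiewicz \& \'Swi\k{a}tkowski \cite{JS} constructed Gromov hyperbolic right-angled Coxeter groups of arbitrarily large virtual cohomological dimension. Whether such groups act convex cocompactly on some $\Hy^N$ is asked by Douba, Fl\'echelles, Weisman \& Zhu \cite{DFWZ}; see also Problem 12.7 of \cite{Kap}. The first actions to try are those in which the generators are reflections. Felikson \& Tumarkin \cite{FT} found particular hyperbolic Coxeter groups with no such action. In the opposite direction, Douba, Lee, Marquis \& Ruffoni \cite{DLMR} recently used large $N$ to build many convex cocompact right-angled reflection groups with three-dimensional limit sets. I know of no earlier upper bound in infinite covolume that is independent of $N$.

\bigskip

This paper answers the displayed question in the negative. The method makes no use of Nikulin's inequality, and it also improves the classical bound in finite volume.

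\subsection{Statements}

By a \emph{reflection group} we mean a discrete group $W$ of isometries of $\Hy^N$, for some $N\ge2$, generated by finitely many reflections in hyperplanes. Denote by $\Lambda(W)$ its limit set, by $\vcd W$ its virtual cohomological dimension and by $r(W)$ the largest rank of a free abelian subgroup.

\begin{teo}\label{main}
Every reflection group $W$ satisfies
$$\dim\Lambda(W)\le 290\qquad\text{and}\qquad \vcd W\le\max\{291,\,r(W)\}.$$
\end{teo}

The term $r(W)$ is needed, because Euclidean reflection groups of every rank act on horospheres. Finite generation is needed too: the reflections in a family of disjoint round balls with dense union generate a discrete group whose limit set is the whole sphere.

\begin{cor}\label{maincor}
\begin{enumerate}
\item There is no Coxeter polyhedron of finite volume in $\Hy^N$ for $N\ge 292$.
\item A Gromov hyperbolic Coxeter group of virtual cohomological dimension at least $292$ is not isomorphic to a reflection group of any $\Hy^N$.
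\end{enumerate}
\end{cor}

Vinberg's bound for compact polyhedra is not improved here, and the constant $290$ is surely far from optimal. For the class of groups studied in \cite{DLMR}, however, the method comes within one of the known examples.

\begin{teo}\label{mainra}
If $W$ is a convex cocompact right-angled reflection group, then $\dim\Lambda(W)\le4$ and $\vcd W\le5$.
\end{teo}

Our main construction resembles, and takes its name and notation from, one of Ruiz Stolowicz \cite{RS}. He decomposes Minkowski space along two isotropic vectors $\eta_1,\eta_2$, takes representations that agree in these two directions, and combines only their remaining, horospherical, parts. The result, which he calls a \emph{horospherical combination}, is a new representation. No theorem of \cite{RS} is needed below, but a similar operation is applied to the mirrors of a single group, this time to produce an obstruction.

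In a horospherical chart the mirrors are round spheres. A combination of many small spheres is a sphere of very small radius. A combination of a mirror with five of its neighbours in the Coxeter diagram is a sphere of \emph{imaginary} radius. By Pythagoras' theorem, two such spheres cannot be orthogonal. This is a quantitative form of a fact exploited in \cite{Vin84}, that two hyperbolic subdiagrams are never orthogonal.

To pass from this inequality to topology we use the recursion on links and deletions of vertices that is customary for bounding the regularity of monomial ideals (see for instance \cite{DHS}). A cohomology class of degree $d$ yields $d$ mirrors through a common point, with some freedom in the order in which they are found. Taking the smallest spheres first forces the remaining diagram to have bounded valency after $62$ mirrors. At most $228$ more can be found after that.

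\section{Preliminaries}

This section fixes the notation and reduces the theorems to a statement about a finite simplicial complex. Subsection 1.1 collects facts on Coxeter diagrams, following \cite{Vin85} and \cite{Hum}. In Subsection 1.2 the arguments of Bestvina \& Mess \cite{BM} and of Davis \cite{Dav} are adapted to groups which may have cusps.

\subsection{Reflection groups and their diagrams}

Let $V$ be a real vector space with a symmetric bilinear form $B$ of signature $(1,N)$. The space $\Hy^N$ is the set of positive lines of $V$. Its closure $D$ in the projective space is regarded as a closed Euclidean ball (the Klein model), and points of $D$ are represented by vectors in one half of the cone $\{B(v,v)\geq 0\}$. If $v\ne0$ and $B(v,v)\ge0$, then $B$ is negative semidefinite on $v^\perp$.

Fix a reflection group $W$, a chamber $Q$ and a point $p$ in the interior of $Q$, with $B(p,p)=1$. The facets of $Q$ are indexed by a finite set $S$, and the reflections in them make $(W,S)$ a Coxeter system. Choose normal vectors $n_a$, for $a\in S$, with $B(n_a,n_a)=-1$ and $B(p,n_a)>0$. The closures in $D$ of the chamber and of its facets are
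$$\Qb=\{v\in D\mid B(v,n_a)\ge0\text{ for all }a\in S\},\qquad \Qb_a=\Qb\cap n_a^\perp .$$
For $v\in\Qb$ write $S_v=\{a\in S\mid v\in\Qb_a\}$.

The Gram matrix $G_{ab}=-B(n_a,n_b)$ has ones on the diagonal. Every other entry is either $-\cos(\pi/m)$, for an integer $m\ge2$, or a number $\le-1$ (see \cite{Vin85}). The \emph{diagram} is the graph on $S$ in which $a\neq b$ are \emph{neighbours} if $G_{ab}\ne0$; in that case $G_{ab}\le-\frac12$. Subsets of $S$ carry the induced graph and its path metric.

A subset $T\subset S$ is \emph{spherical} if the principal submatrix $G_T$ is positive definite, that is, if the subgroup $W_T$ generated by $T$ is finite. It is \emph{semidefinite} if $G_T$ is positive semidefinite. It is \emph{critical} if it is minimal among the subsets that are not semidefinite. Two subsets $A,T$ are \emph{orthogonal} if $G_{ab}=0$ for all $a\in A$ and $b\in T$; in particular they are disjoint.

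For $x\in\R^T$ put $n(x)=\sum x_an_a$ and
$$G[x]=\sum_{a,b}G_{ab}x_ax_b=-B(n(x),n(x)).$$

\begin{lem}\label{nonspherical}
Let $A\subset S$ be non-spherical.
\begin{enumerate}
\item Every subset orthogonal to $A$ is semidefinite.
\item If $A$ is semidefinite, the facets $\Qb_a$ with $a\in A$ have exactly one common point $z$, which lies in $\partial\Hy^N$. Moreover $S_z$ is the unique maximal semidefinite set containing $A$.
\end{enumerate}
\end{lem}
\begin{proof}
There is a non-zero $x\in\R^A$ with $G[x]\le0$. Replacing the coordinates of $x$ by their absolute values does not increase $G[x]$, so we may suppose $x\ge0$. The vector $z=n(x)$ satisfies $B(p,z)>0$ and $B(z,z)\ge0$. Hence $B$ is negative semidefinite on $z^\perp$, which proves 1.

If $A$ is semidefinite, then $G[x]=0$ and $z$ is isotropic. For every semidefinite $T\supset A$, the vector $x$ lies in the kernel of $G_T$, so $B(z,n_a)=0$ for $a\in T$. For $a\notin A$ we have $B(z,n_a)\ge0$ because $x\geq0$. Thus $z\in\Qb$, and $S_z$ contains every such $T$. The set $S_z$ is semidefinite because its normals lie in $z^\perp$. Finally, a common point of the facets in $A$ is a point of $D$ orthogonal to $z$, hence equal to $z$.
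\end{proof}

\begin{lem}\label{nervelemma}
A subset $T\subset S$ is semidefinite if, and only if, the facets $\Qb_a$ with $a\in T$ have a common point.
\end{lem}
\begin{proof}
If $v$ is a common point, the normals lie in $v^\perp$ and $T$ is semidefinite. For the converse we may suppose $T$ spherical, by Lemma \ref{nonspherical}. A positive definite matrix with non-positive off-diagonal entries has an inverse with non-negative entries. So the solution $y$ of $G_Ty=(B(p,n_a))_{a\in T}$ is non-negative. The vector $q=p+n(y)$ satisfies $B(q,n_a)=0$ for $a\in T$, $B(q,n_a)>0$ for $a\notin T$, and $B(q,q)=B(q,p)>0$. It is the required point.
\end{proof}

Denote by $Z$ the set of \emph{cusps}, that is, of points $z\in\Qb$ such that $S_z$ is not spherical. By Lemma \ref{nonspherical} it is a finite subset of $\partial\Hy^N$.

Two classification results will be used. The first is read from the lists of spherical and affine diagrams (Sections 2.4--2.7 of \cite{Hum}).

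\begin{prop}\label{spherical}
In a spherical set every vertex has at most $3$ neighbours, and a ball of radius $k\ge3$ has at most $2k+2$ vertices. A connected spherical set has at most $3$ vertices of valency one.

Each component $A$ of a semidefinite set is spherical or affine. In the second case all the proper subsets of $A$ are spherical and $W_A$ contains $\Z^{|A|-1}$.
\end{prop}

The second follows from the classification of hyperbolic Coxeter simplices.

\begin{prop}\label{critical}
Let $L$ be a critical set.
\begin{enumerate}
\item $L$ is connected and contains a non-spherical subset with at most $9$ vertices.
\item For every $t\in L$, at most one vertex of $L$ is at distance greater than $7$ from $t$ in $L$.
\end{enumerate}
\end{prop}
\begin{proof}
A disconnected set with semidefinite components is semidefinite, so $L$ is connected. If $G_{ab}<-1$ for some $a,b\in L$, then $L=\{a,b\}$ and there is nothing more to prove.

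Otherwise $G_L$ is the cosine matrix of the Coxeter system $(W_L,L)$. It is non-degenerate. Indeed, take $x$ with $G[x]<0$. If $G_L$ had a kernel, we could add a vector of the kernel to $x$ so as to cancel one coordinate, contradicting the minimality of $L$. By Section 6.8 of \cite{Hum}, the system $(W_L,L)$ is therefore hyperbolic in the sense of that book.

The classification of these systems (Section 6.9 of \cite{Hum}) shows that $|L|\le10$, and that $|L|\le5$ if all the proper subsets of $L$ are spherical. This proves 1. It also shows that there are three diagrams with ten vertices. Two of them have as underlying graph the tree with one branch vertex and arms of lengths $1$, $2$ and $6$. The third is a tree of diameter $7$. Statement 2 holds for these two trees, and it holds for every connected graph with at most nine vertices.
\end{proof}

\subsection{The nerve and the limit set}

All cohomology is \v{C}ech cohomology with integer coefficients, and $H_c^*$ denotes cohomology with compact supports.

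Let $K$ be the simplicial complex whose simplices are the semidefinite subsets of $S$, and let $K_T$ be the full subcomplex on $T\subset S$. By Lemma \ref{nervelemma}, $K_T$ is the nerve of a cover of $\Qb^T=\bigcup_{a\in T}\Qb_a$ by compact convex sets. Thus $K_T$ and $\Qb^T$ have the same cohomology.

Define $d(W)$ as the least integer $d\ge0$ such that
$$\Ht^j(K_T)=0\qquad\text{for all }T\subset S\text{ and all }j>d.$$

\begin{prop}\label{vcd}
$\vcd W\le\max\{d(W)+1,\,r(W)\}$.
\end{prop}
\begin{proof}
Let $M\subset K$ be the complex of spherical subsets. By Corollary 8.5.5 of \cite{Dav}, $\vcd W$ is the largest $j+1$ such that $\Ht^j(M_T)\ne0$ for some $T$ with spherical complement. It is therefore enough to show that $\Ht^j(M_T)=0$ for every $T$, whenever $j>d(W)$ and $j\ge r(W)$.

By Lemma \ref{nonspherical}, each simplex of $K$ outside $M$ lies in the simplex $S_z$ for exactly one cusp $z$. Hence
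$$H^{j+1}(K_T,M_T)=\bigoplus_z\Ht^j(M_{T\cap S_z}),$$
where $z$ runs over the cusps for which $T\cap S_z$ is not spherical. By Proposition \ref{spherical}, the complex $M_{T\cap S_z}$ is a join of simplices, one for each spherical component, and of spheres $\mathbf S^{|A|-2}$, one for each affine component $A$. So it is contractible, or it is a sphere of dimension $\sum_A(|A|-1)-1\le r(W)-1$. The claim follows from the exact sequence $\Ht^j(K_T)\to\Ht^j(M_T)\to H^{j+1}(K_T,M_T)$.
\end{proof}

Write $\Lambda=\Lambda(W)$ and $X=D\setminus\Lambda$. A \emph{root half-space} is a component of $D\setminus n^\perp$, where $n^\perp$ is the mirror of a reflection in $W$.

\begin{lem}\label{tiling}
\begin{enumerate}
\item $X=W(\Qb\setminus Z)$, and the closed chambers form a locally finite cover of $X$. The closed chambers containing $v\in\Qb\setminus Z$ are the $w\Qb$ with $w\in W_{S_v}$.
\item Every point of $\Lambda\setminus WZ$ has a basis of neighbourhoods in $D$ consisting of root half-spaces.
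\end{enumerate}
\end{lem}
\begin{proof}
Let $v\in\Qb\setminus Z$. Near $v$, the set $\Qb$ coincides with a chamber of the finite reflection group $W_{S_v}$. Thus $W_{S_v}\Qb$ is a neighbourhood of $v$ in $D$, whose interior meets no other closed chamber. In particular $v\notin\Lambda$.

If $z\in Z$, the infinite discrete group $W_{S_z}$ preserves the horospheres centred at $z$. Its orbits accumulate at $z$, so $z\in\Lambda$.

Finally let $v\notin W\Qb$. The ray from $p$ to $v$ crosses infinitely many mirrors, since otherwise it would end up inside one chamber. The mirrors are locally finite in $\Hy^N$, so the root half-spaces containing $v$ and bounded by these mirrors have Euclidean diameters tending to $0$. Each of them contains a point of $Wp$, so $v\in\Lambda$. These three cases give both statements.
\end{proof}

\begin{lem}\label{halfspace}
If $U$ is a root half-space, then $H_c^j(U\cap\Lambda)=0$ for every $j>d(W)$.
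\end{lem}
\begin{proof}
The closure of $U$ and its intersection with the mirror are both compact and convex, so $H_c^*(U)=0$. By the exact sequence of the closed subset $U\cap\Lambda$ of $U$, it is enough to show that $H_c^{j+1}(U\cap X)=0$. After translating $U$ by an element of $W$, suppose that $p\in U$.

Let $\ell$ be the word length of $(W,S)$. For $w\in W$ define
$$\Out(w)=\{a\in S\mid\ell(wa)>\ell(w)\},\qquad X_w=w\big(\Qb\setminus(Z\cup\Qb^{\Out(w)})\big).$$
For $v\in\Qb\setminus Z$, the point $wv$ belongs to $X_w$ exactly when $w$ is the unique longest element of the coset $wW_{S_v}$. By Lemma \ref{tiling}, the sets $X_w$ partition $X$: a point lies in $X_w$ when $w\Qb$ is the chamber of greatest length containing it.

If $wp\notin U$, then $X_w$ is disjoint from $U$. If $wp\in U$, then $X_w\subset U$. Indeed, let $\sigma$ be the reflection in the mirror bounding $U$. This mirror does not separate $p$ from $wp$, so $\ell(\sigma w)>\ell(w)$. A point of $w\Qb$ on the mirror also lies in $\sigma w\Qb$, and hence it is not in $X_w$.

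Let $Y_k$ be the union of the sets $X_w$ with $wp\in U$ and $\ell(w)\le k$. It is the complement in $U\cap X$ of the closed chambers of length greater than $k$, so it is open. The difference $Y_k\setminus Y_{k-1}$ is the disjoint union of finitely many sets $X_w=w\Qb\cap Y_k$, each closed in $Y_k$. The set $\Qb$ is compact and convex, $Z$ is finite and $j\ge1$. Therefore
$$H_c^{j+1}(X_w)=H^{j+1}\big(\Qb,\,Z\cup\Qb^{\Out(w)}\big)=\Ht^j(K_{\Out(w)})=0.$$
By induction $H_c^{j+1}(Y_k)=0$ for all $k$. The group $H_c^{j+1}(U\cap X)$ is the direct limit of these groups, so it vanishes.
\end{proof}

\begin{prop}\label{limitset}
$\dim\Lambda\le d(W)$.
\end{prop}
\begin{proof}
Suppose that $m=\dim\Lambda>d(W)$. The space $\Lambda$ is compact, metrizable and finite-dimensional. By Alexandroff's theorem (see \cite{Dra}), its covering dimension equals its integral cohomological dimension. Thus $H_c^{m+1}$ vanishes on all open subsets of $\Lambda$, and $H_c^m(O)\ne0$ for some open $O\subset\Lambda$.

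Let $O'$ be the union of the sets $U\cap\Lambda$ contained in $O$, where $U$ is a root half-space. For open sets $O_1,O_2\subset\Lambda$, the Mayer--Vietoris map
$$H_c^m(O_1)\oplus H_c^m(O_2)\longrightarrow H_c^m(O_1\cup O_2)$$
is onto, because $H_c^{m+1}(O_1\cap O_2)=0$. Lemma \ref{halfspace} and a direct limit then give $H_c^m(O')=0$. By Lemma \ref{tiling}, the locally compact space $O\setminus O'$ is contained in $WZ$. It is countable, hence zero-dimensional or empty, and so $H_c^m(O\setminus O')=0$. It follows that $H_c^m(O)=0$, a contradiction.
\end{proof}

\section{A universal bound}

In this section $d(W)$ is bounded by an absolute constant. Subsection 2.1 defines the horospherical combination of mirrors and proves the inequality that drives the argument. Subsection 2.2 describes a procedure that extracts a spherical set from a cohomology class. The two are put together in Subsection 2.3.

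\subsection{Horospherical combinations of mirrors}

Extend $B$ to $V\oplus\R e$, with $e$ orthogonal to $V$ and $B(e,e)=-1$. The vectors
$$\eta_1=p+e,\qquad\eta_2=\tfrac12(p-e)$$
are isotropic and $B(\eta_1,\eta_2)=1$. The space $E=\eta_1^\perp\cap\eta_2^\perp=V\cap p^\perp$ is Euclidean for the form $-B$, and $|\cdot|$ denotes its norm. Rescale the normals so that they have the same components along $\eta_1$ and $\eta_2$:
$$r_a=\frac1{B(p,n_a)},\qquad \nu_a=r_an_a=\tfrac12\eta_1+\eta_2+c_a,\qquad c_a\in E.$$
The horospherical chart $y\mapsto\frac12|y|^2\eta_1+\eta_2+y$ identifies $E$ with $\partial\Hy^{N+1}\setminus\{\eta_1\}$. In this chart the mirror of $a$ is the sphere of centre $c_a$ and radius $r_a$. We call $r_a$ the \emph{radius} of $a$.

Given a probability vector $u=(u_a)_{a\in S}$, the \emph{horospherical combination} of the mirrors with weights $u$ is
$$\nu(u)=\sum_au_a\nu_a=\tfrac12\eta_1+\eta_2+c(u),\qquad c(u)=\sum_au_ac_a .$$
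It represents a sphere with centre $c(u)$ and squared radius
\begin{equation}\label{radius}
R(u)=-B(\nu(u),\nu(u))=\sum_{a,b}G_{ab}\,(u_ar_a)(u_br_b).
\end{equation}
This number may be negative.

\begin{lem}\label{pythagoras}
If $u$ and $u'$ have orthogonal supports and $R(u)<0$, then $R(u)+R(u')>0$.
\end{lem}
\begin{proof}
We have $B(\nu(u),\nu(u'))=0$ and $\nu(u)-\nu(u')=c(u)-c(u')$. Therefore
$$R(u)+R(u')=|c(u)-c(u')|^2\ge0 .$$
Equality would give $\nu(u)=\nu(u')$, and then $R(u)=-B(\nu(u),\nu(u'))=0$.
\end{proof}

\begin{prop}\label{key}
Let $F$ and $Y$ be orthogonal subsets of $S$, such that $r_f\le r_a$ for all $f\in F$ and $a\in Y$. If $x\in\R^Y$ is non-negative and $G[x]<0$, then
$$|F|<\frac{\left(\sum_ax_a\right)^2}{-G[x]}.$$
\end{prop}
\begin{proof}
We may suppose $F\ne\emptyset$. Let $\varrho$ be the largest radius in $F$ and let $u'$ be the uniform probability vector on $F$. The off-diagonal entries of $G$ are non-positive, so (\ref{radius}) gives
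$$R(u')\le\frac1{|F|^2}\sum_{f\in F}r_f^2\le\frac{\varrho^2}{|F|}.$$
Put $\lambda=\sum_{a\in Y}x_a/r_a$, so that $0<\lambda\le\varrho^{-1}\sum_a x_a$. Let $u$ be the probability vector on $Y$ given by $u_a=x_a/(\lambda r_a)$. Then
$$R(u)=\frac{G[x]}{\lambda^2}\le\frac{\varrho^2\,G[x]}{\left(\sum_ax_a\right)^2}<0 .$$
Adding the two estimates and applying Lemma \ref{pythagoras} gives the result.
\end{proof}

\begin{cor}\label{star}
Let $F$ and $Y$ be as in Proposition \ref{key}.
\begin{enumerate}
\item If $Y$ consists of a vertex and five of its neighbours, then $|F|\le43$.
\item If $Y$ consists of three vertices with $G_{ab}\le-1$ for all $a\ne b$ in $Y$, then $|F|\le2$.
\end{enumerate}
\end{cor}
\begin{proof}
For 1, let $x$ be $14$ at the vertex and $6$ at each of the five neighbours. Then $\sum x_a=44$ and
$$G[x]\le14^2+5\cdot6^2-5\cdot14\cdot6=-44.$$
For 2, take $x=(1,1,1)$. Then $\sum x_a=3$ and $G[x]\le-3$.
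\end{proof}

\subsection{Selecting mirrors from a cohomology class}

Fix $d\ge1$ and $T\subset S$ such that $\Ht^d(K_T)\ne0$. For disjoint sets $F,C\subset T$, with $F$ semidefinite, consider the complex
$$K(F,C)=\{\sigma\subset C\mid F\cup\sigma\text{ is semidefinite}\}.$$
The pair $(F,C)$ is called a \emph{state} if
$$F\text{ is spherical},\qquad |F|\le d,\qquad \Ht^{\,d-|F|}\big(K(F,C)\big)\ne0.$$
For example, $(\emptyset,T)$ is a state. A state is \emph{reduced} if $F\cup\{a\}$ is spherical for every $a\in C$.

A full simplex has no reduced cohomology in degrees $\ge0$, and neither has the complex $\{\emptyset\}$. This gives the first part of the next lemma.

\begin{lem}\label{step}
Let $(F,C)$ be a state.
\begin{enumerate}
\item $K(F,C)$ is neither a full simplex nor $\{\emptyset\}$. In particular $F\cup C$ contains a critical set, and $C\neq\emptyset$.
\item If $|F|<d$ and $v\in C$, then at least one of the pairs $(F,C\setminus\{v\})$ and $(F\cup\{v\},C\setminus\{v\})$ is a state.
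\end{enumerate}
\end{lem}
\begin{proof}
Only 2 needs a proof. Put $j=d-|F|\ge1$, $F'=F\cup\{v\}$ and $C'=C\setminus\{v\}$. If $F'$ is not semidefinite, then $K(F,C')=K(F,C)$ and $(F,C')$ is a state. Otherwise $v$ is a vertex of $K(F,C)$ with link $K(F',C')$, and there is an exact sequence
$$\Ht^{j-1}\big(K(F',C')\big)\longrightarrow\Ht^j\big(K(F,C)\big)\longrightarrow\Ht^j\big(K(F,C')\big).$$
If the last group is non-zero, $(F,C')$ is a state. If it is zero, the first group is non-zero, and it remains to see that $F'$ is spherical. If it were not, Lemma \ref{nonspherical} would show that $K(F',C')$ consists of all the subsets of $S_z\cap C'$, for some cusp $z$. Its reduced cohomology in degree $j-1\ge0$ would then vanish.
\end{proof}

Start from $(\emptyset,T)$ and repeat the following two operations as long as $|F|<d$.
\begin{enumerate}
\item \emph{Reduce.} Remove from $C$, one at a time, the vertices $a$ for which $F\cup\{a\}$ is not spherical. By Lemma \ref{step} the result is a reduced state.
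\item \emph{Select.} Choose a vertex $v\in C$. Pass to $(F,C\setminus\{v\})$ if this is a state. Otherwise pass to the state $(F\cup\{v\},C\setminus\{v\})$, and say that $v$ is \emph{accepted}.
\end{enumerate}
Along the procedure $F$ grows, while $C$ and $F\cup C$ shrink. The set $C$ loses a vertex at each round and is never empty. So, however the vertices are selected, the procedure ends at a state with $|F|=d$. We do not control which vertices are accepted, but we are free to choose the rule of selection.

Two rules will be used. The \emph{first rule} selects a vertex of $C$ of smallest radius. As long as only this rule has been used,
\begin{equation}\label{order}
r_f\le r_a\qquad\text{for all }f\in F\text{ and }a\in C.
\end{equation}

\begin{prop}\label{valency}
Suppose $d>62$. Apply the first rule until $62$ vertices have been accepted, reduce, and call the resulting state $(F_0,C_0)$. Then every vertex of $C_0$ has at most $3$ neighbours in $F_0$ and at most $4$ neighbours in $C_0$.
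\end{prop}
\begin{proof}
The state is reduced, so the first bound follows from Proposition \ref{spherical}. Suppose that $Y\subset C_0$ consists of a vertex and five of its neighbours. At most $6\cdot3=18$ vertices of $F_0$ have a neighbour in $Y$. The others form a set orthogonal to $Y$ with at least $44$ elements. In view of (\ref{order}), this contradicts Corollary \ref{star}.
\end{proof}

For the rest of this subsection suppose that $d>62$ and put $S_0=F_0\cup C_0$. Neighbours and valencies are counted in $S_0$. Given $A\subset S_0$ and $a\in A$, let $e(a)$ be the number of neighbours of $a$ outside $A$. Define
$$\omega(A)=18\,|A\cap F_0|+\sum_{a\in A\cap C_0}\max\{18,\,16\,e(a)\}.$$

\begin{prop}\label{second}
If $A\subset S_0$ is not spherical, then $d\le62+\omega(A)$.
\end{prop}
\begin{proof}
Let $A^+\subset S_0$ consist of $A$ and the neighbours of its vertices. A subset of $S_0$ disjoint from $A^+$ is orthogonal to $A$, hence semidefinite by Lemma \ref{nonspherical}. So every critical subset of $S_0$ meets $A^+$.

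Continue the procedure from $(F_0,C_0)$ with the following \emph{second rule}. At a reduced state $(F,C)$, choose a critical set $L\subset F\cup C$ and a vertex $t\in L\cap A^+$. Since $F\cup\{a\}$ is spherical for all $a\in C$, the set $L$ has at least two vertices in $C$. By Proposition \ref{critical}, one of them is at distance at most $7$ from $t$ in $L$. Select a vertex $v\in L\cap C$ closest to $t$ in $L$; it may be $t$ itself. On a shortest path from $t$ to $v$ in $L$, all the vertices other than $v$ belong to $F$.

Let $\Phi\supset F_0$ be the spherical set with $d$ elements obtained at the end. When a vertex $v$ is accepted under the second rule, the whole path from $t$ to $v$ lies in $\Phi$. Hence $\Phi\setminus F_0$ is covered by the balls of radius $7$ in $\Phi$ centred at the vertices $t\in\Phi\cap A^+$.

Assign each such $t$ to a vertex $a\in A$: to itself if $t\in A$, and to one of its neighbours in $A$ otherwise. Fix $a\in A$ and apply Proposition \ref{spherical} to $\Phi$.
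\begin{itemize}
\item If $a\in\Phi$, the balls centred at the vertices assigned to $a$ all lie in the ball of radius $8$ in $\Phi$ centred at $a$. This ball has at most $18$ vertices.
\item If $a\notin\Phi$, then $a\in C_0$ and at most $e(a)$ vertices are assigned to $a$. Each of the corresponding balls has at most $16$ vertices.
\end{itemize}
Summing over $a\in A$ gives $|\Phi\setminus F_0|\le\omega(A)$.
\end{proof}

\begin{lem}\label{choice}
There is a non-spherical set $A\subset S_0$ with $\omega(A)\le228$.
\end{lem}
\begin{proof}
There are two cases.

1) \emph{Some vertex of $C_0$ has valency at least $4$.} Among these vertices choose $a$ with the largest number $j$ of neighbours in $F_0$. By Proposition \ref{valency}, $0\le j\le3$ and every vertex of $C_0$ has valency at most $4+j$.

Let $A$ consist of $a$, its $j$ neighbours in $F_0$, and $4-j$ of its neighbours in $C_0$. The vertex $a$ has four neighbours in $A$, so $A$ is not spherical and $e(a)\le j$. Each other vertex $b\in A\cap C_0$ is a neighbour of $a$, so $e(b)\le3+j$. Therefore
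$$\omega(A)\le18j+\max\{18,16j\}+16\,(4-j)(3+j).$$
For $j=0,1,2,3$ the right-hand side equals $210$, $228$, $228$ and $198$.

2) \emph{Every vertex of $C_0$ has valency at most $3$.} The set $S_0$ contains a critical set. By Proposition \ref{critical}, it contains a minimal non-spherical set $A$ with $2\le|A|\le9$, and $A$ is connected by minimality. Removing from $A$ a vertex of valency one in $A$ leaves a connected spherical set. So, by Proposition \ref{spherical}, at most four vertices have valency one in $A$.

Each of these contributes at most $32$ to $\omega(A)$, since $e(a)\le2$ if it lies in $C_0$. Every other vertex contributes $18$, since $e(a)\le1$ if it lies in $C_0$. Thus $\omega(A)\le4\cdot32+5\cdot18=218$.
\end{proof}

\subsection{The dimension of the limit set}

The preceding results are now assembled, first for arbitrary angles and then for right angles.

\begin{teo}\label{bound}
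Every reflection group satisfies $d(W)\le290$.
\end{teo}
\begin{proof}
Suppose that $\Ht^d(K_T)\ne0$ with $d>62$. By Proposition \ref{second} and Lemma \ref{choice}, $d\le62+228=290$.
\end{proof}

\begin{teo}\label{boundra}
If $W$ is right-angled and convex cocompact, then $d(W)\le4$.
\end{teo}
\begin{proof}
If $G_{ab}=-1$, the product of the two reflections is parabolic. So in the present case $G_{ab}<-1$ whenever $a$ and $b$ are neighbours. A set is then semidefinite if, and only if, it is spherical, and this happens exactly when it spans no edge of the diagram. By Lemma \ref{nonspherical}, no two edges of the diagram are orthogonal. In a reduced state $(F,C)$, the sets $F$ and $C$ are orthogonal, and $C$ spans an edge by Lemma \ref{step}.

Suppose that $\Ht^d(K_T)\ne0$ with $d\ge5$. Apply the first rule until three vertices have been accepted, and reduce. By (\ref{order}) and Corollary \ref{star}, from now on $C$ contains no triangle.

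Next, select vertices that have a neighbour in $C$, until one of them, $v$, is accepted. Let $w$ be a neighbour of $v$ that was in $C$ at that moment. Reduce again, and call the new set $C_1$. It contains no neighbour of $v$. An edge of $C_1$ is not orthogonal to $\{v,w\}$, so one of its ends is a neighbour of $w$. Only one is, because there are no triangles. Hence $C_1$ is bipartite, with parts $P$, the neighbours of $w$, and $P'=C_1\setminus P$.

Finally, select each time a vertex $u\in P\cap C$ with the largest number of neighbours in $C$. Such a vertex is a neighbour of every $b\in P'\cap C$ that has a neighbour in $C$. Indeed, suppose that $b$ is a neighbour of $u'\in P\cap C$ and not of $u$. By the choice of $u$, some $b'\in C$ is a neighbour of $u$ and not of $u'$. The edges $\{u,b'\}$ and $\{u',b\}$ are then orthogonal, which is impossible.

It follows that the vertices of $C\setminus\{u\}$ which are not neighbours of $u$ span no edge. So $K(F\cup\{u\},C\setminus\{u\})$ is a full simplex or $\{\emptyset\}$, and by Lemma \ref{step} the vertex $u$ is not accepted. No fifth vertex is ever accepted, although the procedure must end with $|F|=d\ge5$. This is a contradiction.
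\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainra} and of Corollary \ref{maincor}]
Theorem \ref{main} follows from Theorem \ref{bound} and Propositions \ref{vcd} and \ref{limitset}. A convex cocompact group is Gromov hyperbolic, so it has $r(W)\le1$, and Theorem \ref{mainra} follows in the same way from Theorem \ref{boundra}.

The group of a Coxeter polyhedron of finite volume in $\Hy^N$ has the whole sphere $\partial\Hy^N$ as its limit set. Hence $N-1\le290$, which is the first part of the corollary. A Gromov hyperbolic group contains no copy of $\Z^2$. If it is isomorphic to a reflection group $W$, then $r(W)\le1$ and $\vcd W\le291$, which is the second part.
\end{proof}

By Borcherds' example, the largest dimension of the limit set of a reflection group lies between $20$ and $290$. For convex cocompact right-angled reflection groups, the examples of \cite{DLMR} and Theorem \ref{mainra} leave only the values $3$ and $4$. I do not know which of the two is correct.

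\end{document}
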